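\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\bbH}{\mathbb H}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cc}{\mathbf c}
\newcommand{\fn}{\mathfrak n}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\sm}{\setminus}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\mSLE}{\mathrm{mSLE}}
\newcommand{\tip}{\mathrm{tip}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
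\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\title{Multiple SLE on bordered Riemann surfaces\\ for all $\kappa\in(0,8)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct multiple $\SLE_\kappa$ on every compact bordered Riemann surface, for every $\kappa\in(0,8)$ and every link pattern, and show that it is the only law with the resampling property. Its partition function is finite, even after summing over all homotopy classes of curves. It is also smooth and solves the null-vector equations. This extends the multiple SLE theorems of Ang, Holden, Sun and Yu from polygons to arbitrary topology, and answers their question about general planar domains for $\kappa\in(4,8)$. For $\kappa\in(8/3,4]$ it settles the remaining cases of Lawler's finiteness question for chordal SLE. For $\kappa\in(6,8)$ the main tool is a supersolution, built from the Dirichlet energy of a harmonic function that records the link pattern modulo two.
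\end{abstract}

\section{Introduction}

Multiple $\SLE_\kappa$ describes the joint law of several interfaces in a critical planar model. In simply connected domains it is known to exist and to be unique for all $\kappa\in(0,8)$. Existence for $\kappa\le6$ is proved in~\cite{PW19,Wu20}, and uniqueness in~\cite{BPW21,Zha23}. For $\kappa\in(6,8)$ the difficulty is to show that the partition function is finite. Ang, Holden, Sun and Yu~\cite{AHSY} proved this by conformal welding of quantum disks. Other constructions were given later in~\cite{FLPW,AMY}, and the solutions of the associated PDEs are classified in~\cite{CHW26}.

In other topologies the theory has been developed mainly for simple curves. For $\kappa\le4$, Lawler~\cite{Law09,Law11} defined SLE in multiply connected domains through the Brownian loop measure and asked whether its mass is finite. He proved this for $\kappa\le8/3$ and for annuli; see also~\cite{Zha15}. Aru and Bordereau~\cite{AB24} proved it for $\kappa=4$, and for $\kappa\in(8/3,4)$ when both endpoints lie on the same boundary component. Jahangoshahi and Lawler~\cite{JL18} defined the measure for several curves and proved that its mass is smooth in annuli. Dub\'edat~\cite{Dub15} studied such measures and their null-vector equations on bordered surfaces.

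For $\kappa\in(4,8)$ a curve may touch a hole, or surround it and touch itself. It then lies in no simply connected subdomain, and Lawler's definition does not apply. The existence of multiple SLE in general planar domains in this range is posed as an open problem in~\cite[Section 1.4]{AHSY}. We solve this problem, in any genus. The proof works for all $\kappa\in(0,8)$, and so it also answers Lawler's question.

\subsection{Multiple SLE and partition functions}

Fix $\kappa\in(0,8)$ and set
\[
b=\frac{6-\kappa}{2\kappa},\qquad \cc=\frac{(3\kappa-8)(6-\kappa)}{2\kappa}.
\]
Let $\Sigma$ be the interior of a compact connected Riemann surface $\ol\Sigma$ with nonempty border. Any finitely connected planar domain without point boundary components is an example. A \emph{marked surface} $S=(\Sigma;x_1,\dots,x_{2N})$ carries $2N$ distinct boundary points, each with a local coordinate. A \emph{link} is a homotopy class of paths joining two distinct marked points. A \emph{link pattern} $\alpha=\{a_1,\dots,a_N\}$ is a set of $N$ links that have disjoint simple representatives. The set $\LP(S)$ of link patterns is countable, and is usually infinite.

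Let $X_\alpha(S)$ be the set of tuples $(\eta_1,\dots,\eta_N)$ of curves in $\ol\Sigma$ such that, for each $k$, the curve $\eta_k$ belongs to the class $a_k$, and $a_k$ has a representative disjoint from $\bigcup_{j\ne k}\eta_j$. Then $a_k$ is a link in a component of $\Sigma\sm\bigcup_{j\neq k}\eta_j$, which we call $\Sigma_k$.

A \emph{tube} for a link $a$ is a domain $U\subset\Sigma$ containing a representative of $a$, such that $\ol U$ is a closed disk meeting $\partial\Sigma$ in two arcs around the endpoints of $a$. A curve is \emph{inside} $U$ if it lies in $\ol U$ and avoids the closure of $\Sigma\sm U$. Let $\mu_U$ be chordal $\SLE_\kappa$ in $U$ between the endpoints $x,y$ of $a$, with total mass $H_U(x,y)^b$. Here $H$ is the boundary Poisson kernel, normalized by $H_\bbH(x,y)=(x-y)^{-2}$. Let $m_\Sigma(A,B)$ be the mass of Brownian loops in $\Sigma$ that meet both $A$ and $B$.

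\begin{theorem}\label{thm:existence}
Let $\kappa\in(0,8)$. To every marked surface $S$ and every $\alpha\in\LP(S)$ one can assign a finite nonzero measure $\mSLE_{\kappa,\alpha}(S)$ on $X_\alpha(S)$, conformally covariant with weight $b$ at each marked point, so that the following hold.
\begin{enumerate}[(i)]
\item \emph{Restriction.} Let $U_1,\dots,U_N$ be tubes for $a_1,\dots,a_N$ with disjoint closures. On the event that each $\eta_k$ is inside $U_k$,
\begin{equation}\label{eq:tubes}
\mSLE_{\kappa,\alpha}(S)(d\eta)=\exp\Big(-\frac\cc2\,m_\Sigma\Big(\bigcup_k\eta_k,\ \Sigma\sm\bigcup_kU_k\Big)\Big)\prod_k\mu_{U_k}(d\eta_k).
\end{equation}
\item \emph{Cascade and reversibility.} For any $k$, the measure is obtained by sampling $\eta_k$ from the measure for the single link $a_k$, restricting to the event that the other links have representatives disjoint from $\eta_k$, and sampling the other curves from the product of the measures for the components of $\Sigma\sm\eta_k$. It does not depend on the orientations of the curves.
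\item \emph{Domain Markov property.} The identity~\eqref{eq:markov} holds at every marked point.
\end{enumerate}
\end{theorem}

Property (iii) determines the family. In a polygon, (ii) identifies the measure with that of~\cite{AHSY}. For $\kappa\le4$ almost every configuration is inside some tubes, so by (i) the sum over homotopy classes is the measure of~\cite{Law11,JL18}. We write $\cZ_\alpha(S)$ for the total mass and $\mSLE_{\kappa,\alpha}(S)^\#$ for the normalized measure. When $N=1$ we call the latter the $\SLE_\kappa$ in $\Sigma$ along the given link.

\begin{definition}
An \emph{$N$-global $\SLE_\kappa$ associated with $\alpha$} is a probability measure on $X_\alpha(S)$ under which, for each $k$, the conditional law of $\eta_k$ given the other curves is the $\SLE_\kappa$ in $\Sigma_k$ along $a_k$.
\end{definition}

For many patterns, such as $N\ge2$ curves crossing an annulus, each $\Sigma_k$ is simply connected. The definition then involves only ordinary chordal SLE.

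\begin{theorem}\label{thm:uniqueness}
For every $\kappa\in(0,8)$, every marked surface $S$ and every $\alpha\in\LP(S)$, the measure $\mSLE_{\kappa,\alpha}(S)^\#$ is the unique $N$-global $\SLE_\kappa$ associated with $\alpha$.
\end{theorem}

We turn to the PDEs. Marked surfaces of a given topological type, with a boundary tangent vector at each marked point, form a finite-dimensional Teichm\"uller space $\cM$. A quantity of weight $b$ at each marked point is a function $F$ on $\cM$. Let $z$ be a local coordinate at a marked point $x$, with values in $\ol\bbH$ and $z(x)=0$. Form $S^{t,w}$ by removing the slit $\{z\in[0,2i\sqrt t]\}$, taking $\sqrt{z^2+4t}-w$ as the new local coordinate, and moving $x$ to the zero of this coordinate. The \emph{null-vector operator} is
\begin{equation}\label{eq:D}
\cD_xF(S)=\Big(\frac\kappa2\partial_w^2+\partial_t-\cc\,s\Big)F(S^{t,w})\Big|_{t=w=0},
\qquad s=\lim_{r\to0}\big(H_\Sigma(0,r)-r^{-2}\big),
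\end{equation}
where $H_\Sigma$ is written in the coordinate $z$. In $\bbH$ with its standard coordinate, $s=0$ and
\[
\cD_{x_i}=\frac\kappa2\partial_i^2+\sum_{j\ne i}\Big(\frac2{x_j-x_i}\partial_j-\frac{2b}{(x_j-x_i)^2}\Big).
\]

\begin{theorem}\label{thm:pde}
Let $\kappa\in(0,8)$. For every marked surface, $\cZ(S):=\sum_{\alpha\in\LP(S)}\cZ_\alpha(S)$ is finite. The functions $\cZ_\alpha$ and $\cZ$ are smooth on $\cM$ and are annihilated by $\cD_x$ for every marked point $x$. Under $\mSLE_{\kappa,\alpha}(S)^\#$, the curve from $x$ is initially a Loewner chain driven by $dW_t=\sqrt\kappa\,dB_t+\kappa\,\partial_w\log\cZ_\alpha\,dt$.
\end{theorem}

When $\Sigma$ is a disk, Theorems~\ref{thm:uniqueness} and~\ref{thm:pde} reduce to~\cite[Theorems 1.2 and 1.3]{AHSY}.

\subsection{Bounds on the partition functions}\label{subsec:bounds}

Finiteness comes from explicit bounds. Write $\Sigma=D/\Gamma$, where $D$ is the universal cover, identified with the unit disk. A link $a$ lifts to a $\Gamma$-orbit of \emph{chords}, that is, of pairs $\{\tilde x,\tilde y\}\subset\partial D$. Set $H(a)=H_D(\tilde x,\tilde y)$, computed in the lifted local coordinates. Let $M(\Sigma)<\infty$ be the mass of noncontractible Brownian loops in $\Sigma$.

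Remove from $\partial D$ the limit set of $\Gamma$ and the lifts of the marked points, and call the remaining arcs \emph{gaps}. Given $\alpha$, color the gaps with $0$ and $\pi$, so that two gaps have the same color exactly when an even number of chords of $\alpha$ separate them. Two link patterns are in the same \emph{parity class} if their colorings agree up to exchanging the colors. There are finitely many parity classes, because $\Gamma$ is finitely generated, each of its elements preserves or exchanges the colors, and there are finitely many orbits of gaps.

For a parity class $\cA$, let $h$ be the bounded harmonic extension of its coloring to $D$. Then $|\nabla h|^2$ descends to $\Sigma$, and we let $\cE(S,\cA)$ be the regularized Dirichlet energy~\eqref{eq:energy} of $h$ on $\Sigma$. Finally, set
\[
\lambda=\begin{cases}\max(-\cc,0)/2,&\kappa\in(0,6),\\ (\kappa-6)(\kappa-2)/\kappa,&\kappa\in[6,8).\end{cases}
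\]

\begin{theorem}\label{thm:bounds}
For every $\kappa\in(0,8)$, every marked surface $S$ and every $\alpha\in\LP(S)$,
\begin{equation}\label{eq:bound1}
\cZ_\alpha(S)\le e^{\lambda M(\Sigma)}\prod_{a\in\alpha}H(a)^b.
\end{equation}
If $\kappa\in[6,8)$, then for every parity class $\cA$,
\begin{equation}\label{eq:bound2}
\sum_{\alpha\in\cA}\cZ_\alpha(S)\le e^{\lambda M(\Sigma)-b\,\cE(S,\cA)}.
\end{equation}
\end{theorem}

In $\bbH$ we have $M=0$, and there is only one parity class. For $\kappa\in[6,8)$ and any link pattern $\beta$, \eqref{eq:bound2} and Lemma~\ref{lem:compare} give
\[
\sum_{\alpha}\cZ_\alpha(\bbH;x_1,\dots,x_{2N})\le\prod_{i<j}(x_j-x_i)^{2b(-1)^{j-i}}\le\prod_{\{i,j\}\in\beta}|x_i-x_j|^{-2b}.
\]
Thus the strong power law bound of~\cite{PW19,Wu20} for $\kappa\le6$ holds for all $\kappa<8$, with constant one. This bound was also asked for in~\cite[Section 1.4]{AHSY}. A power law bound sufficient to characterize the functions $\cZ_\alpha$ was proved in~\cite{FLPW}.

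\subsection{Overview of the proof}

We grow the curves in small steps. Each step is a piece of chordal SLE in the universal cover of the \emph{current} surface, weighted by a Brownian loop term. The weight is the one Lawler~\cite{Law11} used for a whole simple curve in an annulus. Since the cover is renewed after each step, the curves are free to change the topology. Two steps involve at most two chords of the cover, so they commute by the known symmetries of one and two SLE curves in a disk. The use of commutation to obtain global symmetries follows~\cite{Dub07,Zha08}.

To bound the mass we look for a supersolution of $\cD_x$ that behaves well when the surface is pinched. For $b>0$, the product of the $H(a)^b$ works by monotonicity of the Poisson kernel. For $b<0$ monotonicity has the wrong sign, and we use $e^{-b\cE}$ instead. At $\kappa=4$ this function is familiar from the free field~\cite{Dub09,PW19,AB24}. We show that for every $\kappa$ its drift is $b(\kappa-4)/3$ times the Schwarzian derivative of a holomorphic self-map of $\bbH$, up to an error controlled by the decrease of $M(\Sigma)$. This Schwarzian is nonnegative, which gives the right sign for $\kappa\ge6$.

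Smoothness follows from hypoellipticity, as in~\cite{Dub15,PW19,AHSY}. Uniqueness follows from irreducibility of the resampling chain, as in~\cite{BPW21,Zha23}.

\subsection{Outlook and perspectives}

\begin{itemize}
\item All our curves end on the boundary. The radial problem raised in~\cite{AHSY}, where curves end at an interior point, is not treated here.
\item We do not use Liouville quantum gravity, and we do not extend the welding identity~\cite[Theorem 1.5]{AHSY}. The functions $\cZ_\alpha(S)$ are the natural candidates for the SLE factor in the law of the moduli when generalized quantum disks are welded into a surface of higher topology.
\end{itemize}

\section{Preliminaries}

Curves are taken modulo reparametrization, and boundary points of slit domains are prime ends. We allow disconnected marked surfaces. For these, measures and partition functions are products over the components, while $M$ and $\cE$ are sums.

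\subsection{Marked surfaces and their universal covers}\label{subsec:cover}

Let $\Lambda$ be the limit set of $\Gamma$, and let $p:\ol D\sm\Lambda\to\ol\Sigma$ be the covering map. The group $\Gamma$ is convex cocompact and $\Lambda$ has zero length. Using geodesic representatives, a link pattern is the same as a $\Gamma$-invariant family of non-crossing chords that pairs up the lifts of the marked points.

Suppose we remove from $\Sigma$ finitely many curves issued from the boundary. Each remaining component is again the interior of a compact bordered surface, and its inclusion into $\Sigma$ extends continuously to the border by Carath\'eodory's theorem. The inclusion is injective on fundamental groups. Hence the universal cover of the component is a component of $D$ minus the lifts of the curves.

For a compact set $K\subset\ol D\sm\Lambda$, let $K^*$ be the closure of $\bigcup_{\sigma\in\Gamma\sm\{\id\}}\sigma K$. We call $K$ \emph{free} if $K\cap K^*=\emptyset$.

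Let $\{\tilde x,\tilde y\}$ be a chord of $\alpha$. A \emph{segment} from $\tilde x$ is an initial part $\xi$ of a chordal Loewner curve from $\tilde x$ to $\tilde y$ that avoids $\Lambda$ and the endpoints of all other chords. It is \emph{complete} if it is the whole curve. It is \emph{admissible} if it does not separate the two endpoints of any other chord.

Let $\xi$ be free and admissible. Its translates are disjoint, and only finitely many of them meet a given compact subset of $\ol D\sm\Lambda$. A path joining the endpoints of a chord can therefore be rerouted around them one at a time. So, after moving each $\sigma\tilde x$ to the tip of $\sigma\xi$, every unfinished chord lies in one component of $D\sm\Gamma\xi$. We write $S\sm\xi$ for the union of the components of $\Sigma\sm p(\xi)$ that carry these chords. Its marked points are those of $S$, with $x$ moved to the tip, or with $x$ and $y$ erased if $\xi$ is complete. The induced link pattern is still denoted by $\alpha$.

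The coloring of each new cover is inherited from the old one: the old boundary keeps its colors, and each side of $\sigma\xi$ takes the color of the gap next to $\sigma\tilde x$ on that side. Indeed, represent each chord by its translate of $\xi$, if any, followed by a geodesic of its component. A path within one component then crosses only the chords of that component. In particular, components without marked points have a single color.

\subsection{The Brownian loop measure}

The Brownian loop measure $m_\Sigma$ is conformally invariant and is compatible with restriction to subdomains~\cite{LW04,WX25}. For a smooth metric on $\ol\Sigma$, the loops of diameter at least $\delta>0$ have finite mass. Hence $M(\Sigma)$ is finite, and locally bounded on $\cM$. Since the heat kernel of $\Sigma$ is the sum over $\Gamma$ of that of $D$, integrating a function against $m_D$ is the same as integrating its sum over closed lifts against $m_\Sigma$.

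For a free set $K$, let $n_K(\omega)$ be the number of closed lifts of the loop $\omega$ that meet $K$. Thus $n_K(\omega)=0$ if $\omega$ is noncontractible. Define
\begin{equation}\label{eq:L}
L_\Sigma(K)=\int\big(n_K(\omega)-\one\{\omega\cap p(K)\ne\emptyset\}\big)\,m_\Sigma(d\omega).
\end{equation}
The negative part of the integral is at most $M(\Sigma)$, and the positive part is at most $m_D(K,K^*)<\infty$.

\begin{lemma}\label{lem:loops}
Let $\xi$ be a free segment. Let $D'$ be a component of $D\sm\Gamma\xi$, covering a component $\Sigma'$ of $\Sigma\sm p(\xi)$. If $\xi'$ is a segment in $D'$ and $\xi\cup\xi'$ is free, then
\begin{equation}\label{eq:cocycle}
L_\Sigma(\xi\cup\xi')=L_\Sigma(\xi)+m_{D\sm\xi}(\xi',\xi^*)+L_{\Sigma'}(\xi').
\end{equation}
If $p(\xi)$ is inside a tube $U$, and $\tilde U$ is the lift of $U$ along $\xi$, then
\begin{equation}\label{eq:Ltube}
L_\Sigma(\xi)=m_D(\xi,D\sm\tilde U)-m_\Sigma(p(\xi),\Sigma\sm U).
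\end{equation}
\end{lemma}
\begin{proof}
Consider the contribution of a loop $\omega$ to $L_\Sigma(\xi\cup\xi')-L_\Sigma(\xi)$. If $\omega$ meets $p(\xi)$, it is the number of closed lifts that meet $\xi'$ and not $\xi$. These lifts all meet $\xi^*$, and they give the middle term of~\eqref{eq:cocycle}. The loops that miss $p(\xi)$ give the last term. For~\eqref{eq:Ltube}, a loop contained in $U$ contributes zero to~\eqref{eq:L}, while every lift of any other loop leaves $\tilde U$.
\end{proof}

\subsection{The regularized Dirichlet energy}

Let $u$ be a bounded harmonic function on a bordered surface $G$, whose boundary values are $0$ or $\pi$ and jump at $k$ points. We allow $u$ to be defined only up to the change $u\mapsto\pi-u$. Let $G_r$ be $G$ minus the half-disks of radius $r$ at the jumps, in given local coordinates, and set
\begin{equation}\label{eq:energy}
\cE(u)=\lim_{r\to0}\Big(\frac1\pi\int_{G_r}|\nabla u|^2+k\log r\Big).
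\end{equation}
Then $e^{-\cE(u)}$ has weight one at each jump. In $\bbH$ with jumps at $x_1<\dots<x_{2N}$, Green's formula gives $e^{-\cE}=\prod_{i<j}(x_j-x_i)^{2(-1)^{j-i}}$. In particular $e^{-\cE}=H_G(x,y)$ if $G$ is simply connected and there are two jumps $x,y$.

The next lemma handles all the times at which a curve changes the topology.

\begin{lemma}\label{lem:pinch}
Let $\xi[0,T]$ be a non-self-crossing curve growing from the boundary of two surfaces $G^1,G^2$, which are identified in a neighborhood of the curve. For $t\le T$, let $u^i_t$ be the bounded harmonic function on $G^i\sm\xi[0,t]$ with boundary values $\pi$ and $0$ on the two sides of $\xi$, and with fixed boundary values in $\{0,\pi\}$ on $\partial G^i$. Suppose that jumps occur only at the tip and at finitely many fixed points, and that the boundary values of $u^1_t$ and $u^2_t$ agree near $\xi(T)$. Then $\cE(u^1_t)-\cE(u^2_t)$ is left-continuous at $T$, provided the same coordinates are used for both functions at the jumps near $\xi(T)$.
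\end{lemma}
\begin{proof}
Let $\varphi$ be a smooth cutoff equal to $1$ near $\xi(T)$. Choose its support so small that the boundary values agree there, and that it contains no fixed jump other than possibly $\xi(T)$. On this support $u_t^1-u_t^2$ has zero boundary values, and by reflection it is $O(|z|)$ in the local coordinate at each jump. For all $t\le T$ close to $T$, Green's formula gives
\[
\pi\big(\cE(u^1_t)-\cE(u^2_t)\big)=-\int(u^1_t-u^2_t)\,\nabla\varphi\cdot\nabla(u^1_t+u^2_t)+\int(1-\varphi)|\nabla u^1_t|^2-\int(1-\varphi)|\nabla u^2_t|^2,
\]
with the last two integrals regularized at the fixed jumps.

The right side involves only regions away from $\xi(T)$, where the domains do not depend on $t$. There $u^i_t-u^i_T$ has zero boundary values. It tends to zero uniformly there, because the harmonic measure of $\xi[t,T]$ does. By Caccioppoli's inequality its gradient tends to zero in $L^2$. By reflection the gradient also tends to zero uniformly near the fixed jumps, where $|\nabla u_T^i|=O(1/|z|)$ is integrable. So all three integrals converge.
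\end{proof}

\subsection{The Schramm-Loewner evolution}\label{subsec:sle}

We use the following facts about chordal $\SLE_\kappa$ in a simply connected domain, for $\kappa\in(0,8)$.
\begin{itemize}
\item[(S1)] It is a continuous curve, and almost surely misses any given boundary point other than its endpoints~\cite{RS05}. With positive probability it misses two given closed boundary arcs that do not contain its endpoints~\cite[Section 2]{MWu17}.
\item[(S2)] It is reversible~\cite{Zha08,MS16}.
\item[(S3)] Take two non-crossing chords. Sample a curve along one of them from $\mu_D$, restrict to the event that it does not separate the other, and sample the second curve from the measure $\mu$ of its complementary component. The resulting measure is finite and nonzero, and does not depend on which chord is taken first. See~\cite{MWe18} and~\cite[Section 2.4]{AHSY}.
\end{itemize}

Given a stopping rule, let $\bbP_{D,x\to y}$ be the law of the stopped $\SLE_\kappa$ from $x$ to $y$ in $D$, and put
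\[
\nu_{D,x\to y}(d\xi)=\frac{H_D(x,y)^b}{H_{D\sm\xi}(\tip,y)^b}\,\bbP_{D,x\to y}(d\xi).
\]
The denominator is $1$ if $\xi$ is complete. We only integrate functions of weight $b$ at the tip against $\nu$, so the choice of coordinate at the tip does not matter.

\begin{lemma}\label{lem:restriction}
Let $U\subset D$ be simply connected and let $A$ be the closure of $D\sm U$. Let $x\in\partial D\sm A$, $y\in\partial D$ and $y'\in\partial U$. Suppose either that $y=y'\notin A$ and $C=\emptyset$, or that $C\subset\ol D$ is a connected compact set containing $y$ and $y'$. Then, for any stopping rule, on the curves that avoid $A\cup C$ we have
\[
\nu_{U,x\to y'}(d\xi)=e^{\frac\cc2m_D(\xi,A)}\,\nu_{D,x\to y}(d\xi).
\]
\end{lemma}
\begin{proof}
Stop the curve also when it comes within distance $\delta$ of $A\cup C$, and set
\[
R_t=e^{\frac\cc2m_D(\xi[0,t],A)}\Big(\frac{H_{U\sm\xi[0,t]}(\tip,y')}{H_{D\sm\xi[0,t]}(\tip,y)}\Big)^b.
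\]
By~\cite[Section 5]{LSW03} and~\cite{LW04}, until $\xi$ disconnects a part of $A$ from $y$, the process $R$ is a local martingale, and weighting by it turns $\bbP_{D,x\to y}$ into $\bbP_{U,x\to y'}$. After such a disconnection the same statement applies in the remaining domains. There are finitely many disconnection times, since each one removes a new boundary arc of length at least $\delta$.

The curve never separates $y$ from $y'$, so a boundary point that it hits lies on the same side for both targets. Lemma~\ref{lem:pinch} therefore shows that, along every curve under consideration, $R$ is positive and continuous at the disconnection times and at the terminal time. Stop when $R$ leaves $(1/n,n)$. Bounded convergence then extends the change of measure through each of these times. Now let $n\to\infty$ and then $\delta\to0$.
\end{proof}

\section{Multiple SLE via the universal cover}\label{sec:construction}

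In this section we construct the measures and prove Theorem~\ref{thm:existence}, apart from finiteness.

\subsection{Growing the curves in steps}

Let $x$ be a marked point and let $\{\tilde x,\tilde y\}$ be a chord of $\alpha$ with $p(\tilde x)=x$. A stopping rule $\tau$ for curves from $\tilde x$ is \emph{free} if every curve stopped by it is free. A \emph{step} from $x$ is the kernel
\begin{equation}\label{eq:step}
\cK^\tau_xF=\int\one\{\xi\text{ is admissible}\}\,e^{\frac\cc2L_\Sigma(\xi)}F(\xi)\,\nu_{D,\tilde x\to\tilde y}(d\xi),
\end{equation}
where $\tau$ is free. Here $F\ge0$ is a function of the projected curves drawn so far, with weight $b$ at each marked point of $S\sm\xi$. The result has weight $b$ at each marked point of $S$, and does not depend on the lift. Steps can thus be composed, with the next step taken in $S\sm\xi$. By~\eqref{eq:Ltube} and Lemma~\ref{lem:restriction}, on segments inside a tube $U$ the measure in~\eqref{eq:step} is
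\begin{equation}\label{eq:steptube}
\one\{\xi\text{ is admissible}\}\,e^{-\frac\cc2m_\Sigma(p(\xi),\Sigma\sm U)}\,\nu_{U,x\to y}(d\xi).
\end{equation}
So~\eqref{eq:step} extends Lawler's rule for an initial segment.

Fix a smooth metric on the initial surface $\ol\Sigma$ and lift it to the cover. Choose $\e>0$ so that all closed balls of radius $4\e$ are free. We keep this metric on every surface obtained by later steps. An \emph{$\e$-step}, denoted by $\cK_x$, stops when the lifted curve reaches distance $\e$ from its current starting point, or is complete.

We keep the name $x$ for the moving tip. Steps at the ends of a finished link act as the identity. For a finished link we record only the whole curve, and forget where the parts grown from its two ends met.

\subsection{Commutation of steps}

\begin{proposition}\label{prop:commute}
\begin{enumerate}[(a)]
\item A step is unchanged if it is split into two steps at an intermediate stopping time.
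\item For any two marked points $x,x'$, the $\e$-steps satisfy $\cK_x\cK_{x'}=\cK_{x'}\cK_x$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: A formula for two steps.} Consider two successive steps, with lifts $\xi,\xi'$ along chords $\ell=\{\tilde x,\tilde y\}$ and $\ell'$. Suppose that the stopping rules force $\xi\cup\xi'$ to be free. The second step takes place in a component $D'$ of $D\sm\Gamma\xi$. We compare it with SLE along $\ell'$ in the component of $D\sm\xi$ that contains $D'$. Write $\nu_{D\sm\xi}$ for the measure $\nu$ of the latter.

The two processes have the same target, with one exception. If $\ell'=\sigma\ell$ with $\sigma\ne\id$ and $\xi'$ starts at $\sigma\tilde y$, then the targets are the tip of $\sigma\xi$ and the point $\sigma\tilde x$. These are joined by the set $C=\sigma\xi$. Since $\xi'$ avoids $\xi^*$, Lemma~\ref{lem:restriction} applies in all cases and gives $\nu_{D'}=e^{\frac\cc2m_{D\sm\xi}(\xi',\xi^*)}\nu_{D\sm\xi}$. By~\eqref{eq:cocycle}, the kernel of the two steps is
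\begin{equation}\label{eq:twosteps}
\one_{\mathrm{adm}}(\xi,\xi')\;e^{\frac\cc2L_\Sigma(\xi\cup\xi')}\;\nu_D(d\xi)\,\nu_{D\sm\xi}(d\xi').
\end{equation}
The indicator says that every unfinished chord, with its endpoints moved to the tips, lies in one component of $D\sm\Gamma(\xi\cup\xi')$. Part (a) now follows from the domain Markov property of SLE in $D$.

\emph{Step 2: The choice of lifts.} In (b) we may assume that $x$ and $x'$ lie on the same component. Fix $\tilde x$. If a lift of $x'$ lies within distance $2\e$ of $\tilde x$, choose it. Otherwise choose any lift. In both cases the union of the two closed $\e$-balls is free, so~\eqref{eq:twosteps} holds for both orders of the steps. If $\ell$ and $\ell'$ are different lifts of one link, freeness also shows that neither step can finish that link.

\emph{Step 3: Symmetry.} The first two factors in~\eqref{eq:twosteps} do not depend on the order. It remains to consider $\nu_D\,\nu_{D\sm\xi}$.

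If $\ell=\ell'$, multiply it by $H^b$ between the two tips, or by $1$ if the link is finished. We obtain the image of $\mu_D$ under the map that records the initial and final parts of the curve in the two balls, or the whole curve if these parts overlap in time. By (S2) this holds for both orders.

If $\ell\ne\ell'$, multiply it by the partition function of what remains of these two chords in $D\sm(\xi\cup\xi')$. This factor is positive and finite by (S3). By (S2), (S3) and the domain Markov property, for both orders we obtain the law of the two stopped curves under the two-curve measure in $D$.
\end{proof}

\subsection{The measure and its properties}

Choose one endpoint of each link, and call these $y_1,\dots,y_N$. For a function $G\ge0$ of the curves, define
\begin{equation}\label{eq:def}
\mSLE_{\kappa,\alpha}(S)[G]=\lim_{n\to\infty}\cK_{y_1}^n\cdots\cK_{y_N}^n\big(G\,\one\{\text{all links are finished}\}\big).
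\end{equation}
The limit is increasing.

\begin{proposition}\label{prop:properties}
The measure~\eqref{eq:def} does not depend on the order of the links, the chosen endpoints, the metric or $\e$. For every marked point $x$ and every free stopping rule $\tau$,
\begin{equation}\label{eq:markov}
\mSLE_{\kappa,\alpha}(S)[G]=\cK_x^\tau\Big(\mSLE_{\kappa,\alpha}(S\sm\xi)\big[G(p(\xi)\oplus\cdot\,)\big]\Big),
\end{equation}
where $\oplus$ denotes concatenation. All assertions of Theorem~\ref{thm:existence} hold, except possibly finiteness.
\end{proposition}
\begin{proof}
The order is irrelevant by Proposition~\ref{prop:commute}(b). If $x,y$ are the ends of one link, then $\cK_x^n\cK_y^n=\cK_y^n\cK_x^n$. Restrict this identity to finished curves that take at most $n$ steps in each direction. The two sides become $\cK_x^n$ and $\cK_y^n$. A continuous curve takes finitely many steps in each direction, so letting $n\to\infty$ proves reversibility.

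Next consider two schemes of steps for one link. Each consists of the $\e$-steps for some metric, possibly preceded by one step with an arbitrary free rule. Refine them by stopping whenever either scheme does. By continuity of the segments, each step of either scheme is split into finitely many parts. By Proposition~\ref{prop:commute}(a), both schemes give the same measure as the refinement. This proves independence of the metric and of $\e$, including for a metric inherited from a larger surface, and it proves~\eqref{eq:markov}. Conformal covariance follows from that of~\eqref{eq:step}.

The other links enter~\eqref{eq:step} only through the indicator. Drawing $\eta_k$ first therefore gives the cascade property. Drawing $\eta_k$ last shows that the measure is carried by $X_\alpha(S)$.

In the setting of~\eqref{eq:tubes}, the lift of a curve inside $U_1$ is free and admissible. Apply~\eqref{eq:markov} and~\eqref{eq:steptube}, stopping when $\xi$ is complete or comes within Euclidean distance $\delta$ of $\xi^*$, and let $\delta\to0$. This gives the factor $e^{-\frac\cc2m_\Sigma(\eta_1,\Sigma\sm U_1)}\mu_{U_1}(d\eta_1)$. Repeat in $\Sigma\sm\eta_1$, and so on. Each loop that meets a curve and leaves $\bigcup_kU_k$ is counted once, at the first curve it meets. This proves~\eqref{eq:tubes}. The right side of~\eqref{eq:tubes} has positive mass by (S1).
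\end{proof}

\section{Finiteness of the partition function and consequences}

We first compute the drift of a function along a step, and exhibit two supersolutions. We then prove Theorem~\ref{thm:bounds} and deduce the remaining statements.

\subsection{Supersolutions of the null-vector equation}

Fix a marked point $x$. Identify $D$ with $\bbH$ so that $\tilde x=0$ and $\tilde y=\infty$, and call the resulting coordinate at $x$ \emph{Fuchsian}. Since $H_\Sigma$ is the sum of $H_\bbH$ over $\Gamma$, in this coordinate the number $s$ in~\eqref{eq:D} equals
\[
\fn=\sum_{\sigma\ne\id}\frac{\sigma'(0)}{\sigma(0)^2}\ \ge0.
\]
This is the mass of noncontractible Brownian bubbles at $x$. We extend it to other coordinates with weight two.

If $F$ has weight $b$ at $x$, then $\cD_xF$ has weight $b+2$; see~\cite{Dub15}. Indeed, by the computation in~\cite[Section 5]{LSW03}, a change of coordinate with Schwarzian derivative $\mathsf S$ adds $\cc\,\mathsf S/6$ to $\frac\kappa2\partial_w^2+\partial_t$, and it adds $\mathsf S/6$ to $s$. So we may compute $\cD_xF$ in the Fuchsian coordinate.

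Let $J$ be the open arc formed by $\tilde x$ and its two adjacent gaps, and let $T$ be the first time the curve $\xi$ hits $\partial D\sm J$. If $t<T$ and $\xi[0,t]$ is free, then it is admissible for every link pattern, and $S_t=S\sm\xi[0,t]$ has the same topological type as $S$. By Lemma~\ref{lem:restriction} with $U=D$ and $C=\partial D\sm J$,
\begin{equation}\label{eq:target}
\text{a step that stops strictly before $T$ does not depend on $\alpha$.}
\end{equation}

Let $\xi$ be an $\SLE_\kappa$ in $(\bbH,0,\infty)$, with Loewner maps $g_t$ and driving function $W_t=\sqrt\kappa B_t$. Use $g_t-W_t$ as the coordinate at the tip and $-1/z$ as the coordinate at $\infty$, so that $\nu=\bbP$. Write $L_t=L_\Sigma(\xi[0,t])$, and let $\Sigma_t$ be the surface underlying $S_t$.

\begin{lemma}\label{lem:ito}
Let $F$ be a smooth function of weight $b$ on $\cM$. As long as $t<T$ and $\xi[0,t]$ is free,
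\[
d\big(e^{\frac\cc2L_t}F(S_t)\big)=e^{\frac\cc2L_t}\big(\sqrt\kappa\,\partial_wF(S_t)\,dB_t+\cD_xF(S_t)\,dt\big),\qquad dM(\Sigma_t)=-2\fn_t\,dt.
\]
\end{lemma}
\begin{proof}
By the bubble decomposition~\cite{LW04}, the loops first hit at time $t$ have intensity $2\,dt$ times the bubble measure at the tip. This gives $dM$. Let $D_t$ be the cover of $\Sigma_t$. The bubbles in $D\sm\xi[0,t]$ that meet $\xi[0,t]^*$ have mass $H_{D\sm\xi[0,t]}-H_{D_t}$, evaluated on the diagonal at the tip. In the same sense $\fn_t=H_{\Sigma_t}-H_{D_t}$. By~\eqref{eq:cocycle},
\[
dL_t=2\big(H_{D\sm\xi[0,t]}-H_{D_t}-\fn_t\big)dt=-2s_t\,dt.
\]
Let $G(t,w)$ be the value of $F$ on $\Sigma_t$ with the marked point at $g_t^{-1}(w)$ and the coordinate $g_t-w$. Near $w=W_t$ this is $C^1$ in $t$ and smooth in $w$. By Loewner's equation, its $t$-derivative at $w=W_t$ is the derivative $\partial_t$ in~\eqref{eq:D}. Apply It\^o's formula to $F(S_t)=G(t,W_t)$.
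\end{proof}

From now on a \emph{class} $\cA$ means a single link pattern if $\kappa<6$, and a parity class if $\kappa\ge6$. Set
\[
\Psi(S)=\begin{cases}\prod_{a\in\alpha}H(a)^b,&\kappa<6,\ \cA=\{\alpha\},\\ e^{-b\,\cE(S,\cA)},&\kappa\ge6,\end{cases}
\qquad\qquad\Phi(S)=e^{\lambda M(\Sigma)}\Psi(S).
\]
The function $\Psi$ has weight $b$. It is smooth on $\cM$, because uniformizations and solutions of the Dirichlet problem depend smoothly on the moduli.

\begin{proposition}\label{prop:super}
We have $\cD_x\Psi\le2\lambda\fn\Psi$. Consequently $e^{\frac\cc2L_t}\Phi(S_t)$ is a positive local supermartingale as long as $t<T$ and $\xi[0,t]$ is free.
\end{proposition}
\begin{proof}
The second claim follows from the first and Lemma~\ref{lem:ito}. We prove the first in the Fuchsian coordinate.

Suppose $\kappa<6$, so that $b>0$. Since $H_\bbH(w,\infty)=1$, the function $\Psi(S^{0,w})$ is constant in $w$. Removing one lift of the slit leaves this kernel equal to $1$ in the coordinate $\sqrt{z^2+4t}$. Removing the other lifts can only decrease it, and the kernels of the other links also decrease. Hence $\partial_t\Psi\le0$ and $\cD_x\Psi\le-\cc\fn\Psi\le2\lambda\fn\Psi$.

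Now suppose $\kappa\ge6$. Choose the colors so that $h=\pi$ just to the left of $0$. Write $h=\im f$ with $f$ holomorphic on $\bbH$. Near $0$,
\[
f(z)=\log z+Bz+\tfrac12Cz^2+O(z^3),\qquad B,C\text{ real}.
\]

\emph{Step 1: First derivatives.} Suppose a half-disk around $x$ is cut out and glued back with the coordinate $z+\delta v(z)$, where $v$ is a real Laurent polynomial. Then
\begin{equation}\label{eq:hadamard}
\partial_\delta\cE\big|_{\delta=0}=\Res_{z=0}\big(v(z)f'(z)^2\big).
\end{equation}
This is Hadamard's variational formula. To verify it, realize the deformation by $z+\delta\chi v$, where $\chi$ is a radial cutoff. To first order its Beltrami coefficient is $\delta v\bar\partial\chi$, supported in a half-annulus. Since $h$ is harmonic, the first variation of the energy may be computed with $h$ fixed. It is therefore a universal multiple of $\operatorname{Re}\int v\,\bar\partial\chi\,(f')^2$. By reflection and Stokes' theorem this is a universal multiple of the residue. For $v=z$ the deformation only rescales the coordinate, and both sides of~\eqref{eq:hadamard} equal $1$.

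We have $(f')^2=z^{-2}+2Bz^{-1}+B^2+2C+O(z)$. Taking $v=-1$ and $v=2/z$ gives
\begin{equation}\label{eq:first}
\partial_w\cE=-2B,\qquad\partial_t\cE=2B^2+4C.
\end{equation}

\emph{Step 2: The second derivative.} When $x$ moves to $w$, the jump of $h$ at $\sigma(0)$ moves to $\sigma(w)$. Let $\epsilon_\sigma=1$ if $\sigma$ preserves the colors, and $\epsilon_\sigma=-1$ otherwise. Differentiating the Poisson integral gives
\[
\partial_wf'(z)\big|_{w=0}=\frac1{z^2}+\sum_{\sigma\ne\id}\frac{\epsilon_\sigma\,\sigma'(0)}{(\sigma(0)-z)^2}.
\]
Compare this with $f'(z)=(z-w)^{-1}+B(w)+C(w)(z-w)+\cdots$. We find $B'(0)=C+\hat\fn$, where $\hat\fn=\sum_{\sigma\neq\id}\epsilon_\sigma\sigma'(0)/\sigma(0)^2$ satisfies $|\hat\fn|\le\fn$. Hence $\partial_w^2\cE=-2C-2\hat\fn$. Together with~\eqref{eq:first} and $2\kappa b=6-\kappa$, this yields
\begin{equation}\label{eq:drift}
\begin{split}
\frac{\cD_x\Psi}{\Psi}&=\frac\kappa2\big(4b^2B^2+2bC+2b\hat\fn\big)-b(2B^2+4C)-\cc\fn\\
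&=b(\kappa-4)(C-B^2)+\kappa b\,\hat\fn-\cc\fn.
\end{split}
\end{equation}

\emph{Step 3: The sign.} Since $0<h<\pi$, the function $-e^{-f}$ maps $\bbH$ into $\bbH$. Near $0$,
\[
-e^{-f(z)}=-\frac1z+B+\frac{C-B^2}2\,z+O(z^2).
\]
Removing the atom at $0$ from its Herglotz representation leaves a function with nonnegative imaginary part, which is real on an interval around $0$. Its derivative at $0$ is nonnegative, so $C\ge B^2$. As $b(\kappa-4)\le0$, the right side of~\eqref{eq:drift} is at most $(\kappa|b|+|\cc|)\fn=2\lambda\fn$.
\end{proof}

\begin{lemma}\label{lem:compare}
If $\alpha$ belongs to the parity class $\cA$, then $\cE(S,\cA)\le-\sum_{a\in\alpha}\log H(a)$.
\end{lemma}
\begin{proof}
For each chord $\ell$ of $\alpha$, let $\theta_\ell$ be the harmonic function on $D$ with boundary values $0$ and $\pi$ on the two sides of $\ell$. It equals $\pi/2$ on the geodesic of $\ell$. Let $\theta=\max_\ell\min(\theta_\ell,\pi-\theta_\ell)$; locally this is a maximum over finitely many chords. The geodesics cut $D$ into regions, which inherit the coloring. Put $u=\theta$ in the regions of color $0$ and $u=\pi-\theta$ in the others.

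The function $u$ is continuous, and has the same boundary values and the same symmetry under $\Gamma$ as $h$. Near an endpoint of $\ell$ it equals $\theta_\ell$ or $\pi-\theta_\ell$. Dirichlet's principle gives $\cE(h)\le\cE(u)$. Moreover $|\nabla u|^2\le\sum_\ell|\nabla\theta_\ell|^2$ almost everywhere. Integrating this over a fundamental domain and unfolding each orbit of chords gives $\cE(u)\le-\sum_a\log H(a)$.
\end{proof}

\subsection{Proof of the bounds}

\begin{proposition}\label{prop:bound}
For every marked surface $S$ and every class $\cA$, we have $\sum_{\alpha\in\cA}\cZ_\alpha(S)\le\Phi(S)$.
\end{proposition}
\begin{proof}
\emph{Step 1: The setup.} Both sides are multiplicative over components, so let $S$ be connected. We use induction on $d(S)=2N-3\chi(\Sigma)$, where $\chi$ is the Euler characteristic. The smallest value is $d=-1$, for the disk with one link. There both sides equal $H^b$.

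For larger $d$, fix a marked point $x$, a metric and $\e$. Let $\cZ^{(n)}_\alpha$ be the mass of the configurations in which the curve from $x$ is finished within $n$ $\e$-steps. By monotone convergence it suffices to prove $\sum_{\alpha\in\cA}\cZ_\alpha^{(n)}\le\Phi$. We do so by a second induction on $n$, for $S$ and all the surfaces of the same type obtained from it by steps from $x$. For $n=0$ the left side is zero.

Let $\tau$ be the minimum of $T$ and the end of the first $\e$-step. Let $\tau_k$ be the minimum of $\tau$ and the first time that $\xi$ is within distance $1/k$ of $\partial D\sm J$. Then $\tau_k\uparrow\tau$, and $\tau_k=\tau$ for large $k$ if $\tau<T$. Let $\tilde y_\alpha$ be the point paired with $\tilde x$ by $\alpha$, and let $\bbP_\alpha=\bbP_{D,\tilde x\to\tilde y_\alpha}$ be the law of $\xi[0,\tau]$. Put
\[
Y^\alpha_t=e^{\frac\cc2L_t}\,\Phi(S_t)\,\frac{H_D(\tilde x,\tilde y_\alpha)^b}{H_{D\sm\xi[0,t]}(\tip,\tilde y_\alpha)^b}.
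\]
By~\eqref{eq:target}, the law of $\xi[0,\tau_k]$ under $Y^\alpha_{\tau_k}\,d\bbP_\alpha$ is a measure $\rho_k$ that does not depend on $\alpha$. By Proposition~\ref{prop:super}, its mass is at most $\Phi(S)$.

\emph{Step 2: The surface at time $\tau$.} Fix a path $\xi[0,\tau]$, and consider the patterns $\alpha\in\cA$ for which it is an admissible segment. We claim that they all give the same marked surface $S_\tau$. The only ambiguity arises when $\tau=T$ and $\xi(T)$ lies in a gap, since the tip must then be placed on one of the two sides of the contact point. By admissibility, no chord separates this gap from $\{\tilde x,\tilde y_\alpha\}$. So the gap lies to the left of that chord exactly when it has the color of the gap to the left of $\tilde x$. This is determined by $\cA$, which proves the claim.

The induced patterns on $S_\tau$ are distinct, since concatenation with $\xi$ recovers $\alpha$. They lie in one class, since colorings are inherited. Thus $\Phi(S_\tau)$ and $Y^\alpha_\tau$ are well defined.

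If $\tau=T$, every component of $S_\tau$ has a smaller value of $d$. Indeed, up to unmarked disks cut off earlier, the surface has been cut along one arc, which raises $\chi$ by one and leaves at most two pieces. If the link is finished, the sum of $d$ over the pieces is $d(S)-5$, and each piece has $d\ge-3$. Otherwise the sum is $d(S)-3$. In that case no piece is an unmarked disk, because $\xi(T)\notin\ol J$, so each piece has $d\ge-1$.

Define functions of the path by
\[
f_\alpha=\frac{\one\{\xi[0,\tau]\text{ is admissible for }\alpha\}}{\Phi(S_\tau)}\Big(\one_{\tau=T}\,\cZ_\alpha(S_\tau)+\one_{\tau<T}\,\cZ^{(n-1)}_\alpha(S_\tau)\Big).
\]
The two induction hypotheses and~\eqref{eq:markov} give
\begin{equation}\label{eq:falpha}
\sum_{\alpha\in\cA}f_\alpha\le1,\qquad\cZ^{(n)}_\alpha(S)\le\bbE_\alpha[f_\alpha Y^\alpha_\tau].
\end{equation}

\emph{Step 3: The limit at a pinch.} We claim that, if $\xi[0,\tau]$ is admissible for $\alpha$, then
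\begin{equation}\label{eq:liminf}
Y^\alpha_\tau\le\liminf_{k\to\infty}Y^\alpha_{\tau_k}.
\end{equation}
We may assume $\tau=T$. We have $L_t\to L_T$ by dominated convergence in~\eqref{eq:L}. Also $M(\Sigma_t)\ge M(\Sigma_T)$ and $\lambda\ge0$. It remains to treat $\Psi(S_t)/H_{D\sm\xi[0,t]}(\tip,\tilde y_\alpha)^b$.

For $\kappa\ge6$, apply Lemma~\ref{lem:pinch} with $G^1=\Sigma$ colored by $\cA$, and $G^2=D$ colored by the single chord $\{\tilde x,\tilde y_\alpha\}$. These surfaces are identified near the curve because it is free. The colors agree near $\xi(T)$ by Step 2. Components without marked points carry no energy. So the ratio converges to its value at $T$.

For $\kappa<6$, the factors of $\Psi(S_t)$ coming from the other links are at least their values at $T$, by monotonicity. Let $U$ be the component of $D\sm\xi[0,T]^*$ along $\xi$. For the link being drawn,
\[
\frac{H_{D_t}(\tip,\tilde y_\alpha)}{H_{D\sm\xi[0,t]}(\tip,\tilde y_\alpha)}\ge\frac{H_{U\sm\xi[0,t]}(\tip,\tilde y_\alpha)}{H_{D\sm\xi[0,t]}(\tip,\tilde y_\alpha)},
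\]
with equality at $t=T$. The right side is left-continuous at $T$ by Lemma~\ref{lem:pinch}. Since $b>0$, this proves~\eqref{eq:liminf}.

\emph{Step 4: Summing over the class.} The measures $\bbP_\alpha$ need not be equivalent at time $T$, so we pass to the times $\tau_k$. Let $\bbP$ be a convex combination of all the $\bbP_\alpha$, $\alpha\in\cA$, with positive coefficients. Let $f^k_\alpha$ be the conditional expectation of $f_\alpha$ given $\xi[0,\tau_k]$ under $\bbP$. Then $\sum_\alpha f_\alpha^k\le1$. By continuity, the paths $\xi[0,\tau_k]$ together determine $\xi[0,\tau]$. Hence $f^k_\alpha\to f_\alpha$ almost surely under $\bbP$, and so under each $\bbP_\alpha$. By~\eqref{eq:falpha}, \eqref{eq:liminf} and Fatou's lemma,
\[
\sum_{\alpha\in\cA}\cZ^{(n)}_\alpha(S)\le\liminf_{k\to\infty}\sum_{\alpha\in\cA}\bbE_\alpha\big[f^k_\alpha Y^\alpha_{\tau_k}\big]=\liminf_{k\to\infty}\int\sum_{\alpha\in\cA}f^k_\alpha\,d\rho_k\le\Phi(S).\qedhere
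\]
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:existence} and~\ref{thm:bounds}]
Proposition~\ref{prop:bound} gives~\eqref{eq:bound1} for $\kappa<6$ and~\eqref{eq:bound2} for $\kappa\ge6$. In the latter case $b\le0$, so~\eqref{eq:bound1} follows from~\eqref{eq:bound2} and Lemma~\ref{lem:compare}. In particular $\cZ_\alpha(S)<\infty$. With Proposition~\ref{prop:properties}, this proves Theorem~\ref{thm:existence}.
\end{proof}

For small $b>0$, the sum of $H(a)^b$ over all homotopy classes of paths may diverge. Only simple classes occur in link patterns, however, and these are sparse, as in the work of Birman and Series~\cite{BS85}.

\begin{lemma}\label{lem:sum}
The function $\cZ=\sum_{\alpha}\cZ_\alpha$ is locally bounded on $\cM$.
\end{lemma}
\begin{proof}
For $\kappa\ge6$, sum~\eqref{eq:bound2} over the finitely many parity classes. For $\kappa<6$, by~\eqref{eq:bound1} it suffices to bound $\sum_aH(a)^b$ over the simple links $a$ between two given marked points.

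Fix a triangulation of $\ol\Sigma$ whose vertices lie on the boundary and include the marked points. A simple arc between vertices that is not an edge is determined up to homotopy by its minimal intersection numbers with the edges. So the number of simple links with total intersection number $n$ grows at most polynomially in $n$.

Fix lifts $\tilde x,\tilde y$ of the two points. A link with intersection number $n$ has a chord $\{\tilde x,\sigma\tilde y\}$, where $\sigma$ has word length at least $n/C-C$. Since $\Gamma$ is convex cocompact and $\tilde x,\tilde y\notin\Lambda$, the derivative $|\sigma'(\tilde y)|$ decays exponentially in the word length, while $|\tilde x-\sigma\tilde y|$ is bounded below. Hence $H(a)\le Ce^{-n/C}$, with $C$ locally bounded on $\cM$. The sum converges because $b>0$.
\end{proof}

\subsection{Smoothness of the partition function}

\begin{proof}[Proof of Theorem~\ref{thm:pde}]
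The disk with one link is explicit, and we exclude it. Let $Z$ denote $\cZ_\alpha$ or $\cZ$. It is Borel by~\eqref{eq:def}, and locally bounded by Lemma~\ref{lem:sum}.

\emph{Step 1: Hypoellipticity.} Let $\cM'$ be the Teichm\"uller space obtained by forgetting $x$. Locally choose uniformizations by $\bbH$ that depend smoothly on $m\in\cM'$, and let $w$ be the position of $\tilde x$. Using these coordinates at $x$, functions of weight $b$ become functions of $(m,w)$, and
\[
\cD_x=\frac\kappa2\partial_w^2+X+V
\]
for a smooth vector field $X$ and a smooth function $V$.

Cotangent vectors to $\cM'$ are holomorphic quadratic differentials $q(z)dz^2$ that are real on the boundary and have at most double poles at the remaining marked points. The $\cM'$-component of $X$ is the deformation given by the vector field $2/(z-w)$. Up to a fixed nonzero factor, its pairing with $q$ is $\Res_{z=w}q(z)/(z-w)=q(w)$. The $n$-th iterated bracket of $\partial_w$ with $X$ therefore pairs with $q$ to give $q^{(n)}(w)$. If all these numbers vanish, then $q=0$. So the brackets, together with $\partial_w$, span the tangent space. By H\"ormander's theorem~\cite{Hor67}, $\cD_x$ and its adjoint are hypoelliptic, and remain so after adding a constant.

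\emph{Step 2: A Feynman--Kac identity.} In the setting of Lemma~\ref{lem:ito}, let $\tau$ be the first time that $t$ or $|W_t|$ reaches a small number $\delta$. Then $\xi[0,\tau]$ is small, so it is free and $\tau<T$. Let $F_0$ be the function of weight $b$ that equals $1$ in our coordinates. Change time by $dr=\phi_t'(0)^2dt$, where $\phi_t$ is the transition from $g_t-W_t$ to the chosen coordinate on $S_t$.

Weight the law of $\xi$ by $\exp(\frac\cc2L_t-\int V\,dr)F_0(S_t)$, which is a bounded martingale up to $\tau$. By Lemma~\ref{lem:ito}, under the new law the point $\mathbf x_r=(m,w)$ representing $S_t$ is a diffusion with generator $\frac\kappa2\partial_w^2+X$, up to time $r(\tau)$. By~\eqref{eq:markov} and~\eqref{eq:target},
\[
Z(\mathbf x_0)=\bbE\Big[\exp\Big(\int_0^{r\wedge r(\tau)}V(\mathbf x_u)\,du\Big)Z(\mathbf x_{r\wedge r(\tau)})\Big].
\]
Up to $\tau$, the drift of $W$ is bounded and the two clocks are comparable. So $\bbP[r(\tau)\le r]=o(r)$ as $r\to0$, locally uniformly in $\mathbf x_0$. Cut off $X$, $V$ and $Z$ outside a larger coordinate neighborhood, and let $P_r$ be the Feynman--Kac semigroup of the resulting operator. Then
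\begin{equation}\label{eq:FK}
P_rZ-Z=o(r)\quad\text{locally uniformly.}
\end{equation}

\emph{Step 3: Conclusion.} For a test function $\varphi$ we have $(P_r^*\varphi-\varphi)/r\to\cD_x^*\varphi$ in $L^1$. So~\eqref{eq:FK} gives $\cD_xZ=0$ in the sense of distributions. By Step 1, $Z$ agrees almost everywhere with a smooth solution $\tilde Z$.

For large $\beta$, the measure $G=\int_0^\infty e^{-\beta r}P_r(\mathbf x_0,\cdot)\,dr$ solves $(\beta-\cD_x^*)G=\delta_{\mathbf x_0}$. By Step 1 it has a smooth density in a punctured neighborhood of $\mathbf x_0$. It has no atom, because $w$ is a Brownian motion with bounded drift. Hence $Z(\mathbf x_r)=\tilde Z(\mathbf x_r)$ almost surely on that neighborhood, for almost every $r$. Letting $r\to0$ along such values in~\eqref{eq:FK} gives $Z(\mathbf x_0)=\tilde Z(\mathbf x_0)$. So $Z$ is smooth.

Finally, by~\eqref{eq:markov}, the law of $\xi[0,\tau]$ under $\mSLE_{\kappa,\alpha}(S)^\#$ has density $e^{\frac\cc2L_\tau}\cZ_\alpha(S_\tau)/\cZ_\alpha(S)$ with respect to $\SLE_\kappa$. Lemma~\ref{lem:ito} and Girsanov's theorem give the equation for $W$.
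\end{proof}

\subsection{Uniqueness}

\begin{proof}[Proof of Theorem~\ref{thm:uniqueness}]
Drawing $\eta_k$ last in~\eqref{eq:def} shows that $\mSLE_{\kappa,\alpha}(S)^\#$ is an $N$-global $\SLE_\kappa$. For uniqueness, let $R$ be the kernel that resamples $\eta_1,\dots,\eta_N$ in turn. Every $N$-global $\SLE_\kappa$ is invariant under each single resampling. Started from such a law, the chain almost surely stays in $X_\alpha(S)$.

For a tube $U$, let $\varphi_U$ be $\mu_U$ restricted to curves inside $U$. It is nonzero by (S1). Suppose $U$ is a tube for $a_k$ whose closure avoids the other curves. By~\eqref{eq:tubes} in $\Sigma_k$, the law of the resampled curve, restricted to curves inside $U$, is equivalent to $\varphi_U$.

Such a tube always exists, by the definition of $X_\alpha(S)$. So after one application of $R$, with positive probability the curves are pairwise disjoint and each is inside a tube. There are then tubes with disjoint closures in small disjoint neighborhoods of these curves. With positive probability a second application puts the curves inside these tubes.

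Fix tubes $U_1,\dots,U_N$ for $\alpha$ with disjoint closures. Homotopic systems of disjoint simple arcs are ambient isotopic~\cite[Chapters 1 and 2]{FM12}. By discretizing an isotopy, any system of disjoint tubes can be joined to $(U_k)$ by a finite chain of such systems, in which tubes for different links in consecutive systems have disjoint closures. With positive probability, each application of $R$ moves the curves one place along the chain. Hence, with $\varphi=\prod_k\varphi_{U_k}$,
\[
\varphi\ll\sum_{n\ge1}R^n(\eta,\cdot)
\]
for almost every $\eta$ under any $N$-global $\SLE_\kappa$.

Suppose that $\rho\ne\rho'$ are two $N$-global $\SLE_\kappa$ laws. The positive and negative parts of $\rho-\rho'$ are nonzero, $R$-invariant and dominated by $\rho+\rho'$. By the last display, $\varphi$ is absolutely continuous with respect to each of them. They are mutually singular, so $\varphi=0$, a contradiction.
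\end{proof}

\begin{thebibliography}{MWu17}
\small
\bibitem[AB24]{AB24} J.~Aru and P.~Bordereau. SLE and its partition function in multiply connected domains via the Gaussian free field and restriction measures. arXiv:2405.20148.
\bibitem[AHSY23]{AHSY} M.~Ang, N.~Holden, X.~Sun and P.~Yu. Conformal welding of quantum disks and multiple SLE: the non-simple case. arXiv:2310.20583.
\bibitem[AMY25]{AMY} V.~Ambrosio, J.~Miller and Y.~Yuan. Multiple SLE$_\kappa$ from CLE$_\kappa$. Preprint, 2025.
\bibitem[BPW21]{BPW21} V.~Beffara, E.~Peltola and H.~Wu. On the uniqueness of global multiple SLEs. \emph{Ann. Probab.} 49, 2021.
\bibitem[BS85]{BS85} J.~Birman and C.~Series. Geodesics with bounded intersection number on surfaces are sparsely distributed. \emph{Topology} 24, 1985.
\bibitem[CHW26]{CHW26} M.~Chen, C.~Huang and H.~Wu. Classification of commutation relation for multi-chordal SLE. arXiv:2610.04362.
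\bibitem[Dub07]{Dub07} J.~Dub\'edat. Commutation relations for Schramm-Loewner evolutions. \emph{Comm. Pure Appl. Math.} 60, 2007.
\bibitem[Dub09]{Dub09} J.~Dub\'edat. SLE and the free field: partition functions and couplings. \emph{J. Amer. Math. Soc.} 22, 2009.
\bibitem[Dub15]{Dub15} J.~Dub\'edat. SLE and Virasoro representations: localization. \emph{Comm. Math. Phys.} 336, 2015.
\bibitem[FLPW24]{FLPW} Y.~Feng, M.~Liu, E.~Peltola and H.~Wu. Multiple SLEs for $\kappa\in(0,8)$: Coulomb gas integrals and pure partition functions. arXiv:2406.06522.
\bibitem[FM12]{FM12} B.~Farb and D.~Margalit. \emph{A Primer on Mapping Class Groups}. Princeton University Press, 2012.
\bibitem[H\"or67]{Hor67} L.~H\"ormander. Hypoelliptic second order differential equations. \emph{Acta Math.} 119, 1967.
\bibitem[JL18]{JL18} M.~Jahangoshahi and G.~Lawler. Multiple-paths SLE$_\kappa$ in multiply connected domains. arXiv:1811.05066.
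\bibitem[Law09]{Law09} G.~Lawler. Partition functions, loop measure, and versions of SLE. \emph{J. Stat. Phys.} 134, 2009.
\bibitem[Law11]{Law11} G.~Lawler. Defining SLE in multiply connected domains with the Brownian loop measure. arXiv:1108.4364.
\bibitem[LSW03]{LSW03} G.~Lawler, O.~Schramm and W.~Werner. Conformal restriction: the chordal case. \emph{J. Amer. Math. Soc.} 16, 2003.
\bibitem[LW04]{LW04} G.~Lawler and W.~Werner. The Brownian loop soup. \emph{Probab. Theory Related Fields} 128, 2004.
\bibitem[MS16]{MS16} J.~Miller and S.~Sheffield. Imaginary geometry III: reversibility of SLE$_\kappa$ for $\kappa\in(4,8)$. \emph{Ann. of Math.} 184, 2016.
\bibitem[MWe18]{MWe18} J.~Miller and W.~Werner. Connection probabilities for conformal loop ensembles. \emph{Comm. Math. Phys.} 362, 2018.
\bibitem[MWu17]{MWu17} J.~Miller and H.~Wu. Intersections of SLE paths: the double and cut point dimension of SLE. \emph{Probab. Theory Related Fields} 167, 2017.
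\bibitem[PW19]{PW19} E.~Peltola and H.~Wu. Global and local multiple SLEs for $\kappa\le4$ and connection probabilities for level lines of GFF. \emph{Comm. Math. Phys.} 366, 2019.
\bibitem[RS05]{RS05} S.~Rohde and O.~Schramm. Basic properties of SLE. \emph{Ann. of Math.} 161, 2005.
\bibitem[Wu20]{Wu20} H.~Wu. Hypergeometric SLE: conformal Markov characterization and applications. \emph{Comm. Math. Phys.} 374, 2020.
\bibitem[WX25]{WX25} Y.~Wang and Y.~Xue. The Brownian loop measure on Riemann surfaces and applications to length spectra. \emph{Comm. Pure Appl. Math.} 78, 2025.
\bibitem[Zha08]{Zha08} D.~Zhan. Reversibility of chordal SLE. \emph{Ann. Probab.} 36, 2008.
\bibitem[Zha15]{Zha15} D.~Zhan. Reversibility of whole-plane SLE. \emph{Probab. Theory Related Fields} 161, 2015.
\bibitem[Zha23]{Zha23} D.~Zhan. Existence and uniqueness of nonsimple multiple SLE. arXiv:2308.13886.
\end{thebibliography}

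\end{document}
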